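# Counting measures and the strong partition property at successor Suslin cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume ZF + AD + DC. Let λ be a Suslin cardinal of cofinality ω that carries at most λ measures. We show that λ⁺ has the strong partition property, and that the next Suslin cardinal above λ⁺ satisfies the same hypothesis. It follows that every regular Suslin cardinal in a projective-like hierarchy whose base has countable cofinality has the strong partition property, however high that hierarchy lies.

## 1. Introduction

We work in ZF + AD + DC. A *measure* is a countably complete ultrafilter, possibly principal. We write β(X) for the set of measures on X.

A central problem of Jackson's programme [J3] is whether every regular Suslin cardinal κ > ω has the strong partition property κ → (κ)^κ. Such a κ is either a limit of Suslin cardinals, or λ⁺ for a Suslin cardinal λ of cofinality ω. (We count ω as a Suslin cardinal.)

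**Previous results.**

- The limit case follows from Kechris–Kleinberg–Moschovakis–Woodin [KKMW] and Steel's closure theorems for pointclasses; see [AJL].
- In the successor case, Martin proved the property for ω₁, and Kunen proved the weak partition property for δ¹₃ (see [So]).
- Jackson proved the strong property for the odd projective ordinals by his theory of descriptions [J1, J2, J3]. That theory analyses all lower measures inductively. It reaches only an initial segment of the Suslin cardinals, below the first weakly inaccessible cardinal.

To my knowledge, no successor Suslin cardinal beyond that segment was known to have the strong partition property. There has been recent progress on the global theory of measures, notably Goldberg's proof of the Ultrapower Axiom below Θ from AD⁺ [G]; see also [GS]. Those results are not used here.

**New results.** Call a Suslin cardinal λ of cofinality ω *thin* if |β(λ)| ≤ λ.

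**Theorem A.** If λ is thin, then λ⁺ has the strong partition property.

**Theorem B.** If λ is thin, then so is the least Suslin cardinal above λ⁺.

**Theorem C.** The following cardinals are thin:

1. ω;
2. every limit of Suslin cardinals of cofinality ω;
3. the least Suslin cardinal, if there is one, above a Suslin cardinal γ for which the γ-Suslin sets are closed under ∀^ℝ.

**Main Theorem.** Let λ₀ be as in Theorem C, and let λₙ₊₁ be the least Suslin cardinal above λₙ⁺. Then every λₙ⁺ has the strong partition property.

This settles the problem for all projective-like hierarchies of types I and IV. In particular, in L(ℝ) the successor cardinals with the strong partition property are cofinal in δ²₁. The case λ₀ = ω gives Jackson's partition theorem without descriptions.

I do not settle the full problem. The hierarchies of types II and III, whose base has uncountable cofinality, remain open. By Theorems A and B, it would suffice to show that the first Suslin cardinal above each such base is thin.

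**Method.** Sargsyan [Sa] bounds the extenders of HOD by replacing their generators with a measure induced by Martin's measure. He shows that all the generators are functions of one generic point, and then applies Kunen's theorem that measures are ordinal definable.

Our argument also bounds a structure through its measures, though we use no theorem of [Sa]. If there are few measures, boundedly simple sets separate them, and this makes *all* sets simple (Lemma 4). Conversely, every measure is generated by generic points of few kinds, so the measures can be counted (Sections 5 and 6).

The diagonal argument in Lemma 2 is Martin's, and Lemmas 3 and 5 are Kunen's. Lemma 7 is a variant of the Martin tree. Reducing ordinals to indiscernibles goes back to Kunen and Jackson.

## 2. Quoted facts

Pointclasses are boldface. Each real x codes a Lipschitz function ℓₓ, and ≤_L is Lipschitz reducibility. For a measure ν, we write j_ν(X) for the ultrapower of X, identified with an ordinal when X is one. The rank of a wellfounded relation is the supremum of the ranks of its points. Unless otherwise indicated, the facts below can be found in [J3].

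**(F1)** Every set of reals has the Baire property. Wellordered unions of meager sets are meager, and wellorderable sets of reals are countable. For all sets of reals A and B, either A ≤_L B or B ≤_L ¬A.

**(F2) (Kunen.)** Every countably complete filter on an ordinal ρ < Θ extends to a measure. Suppose x ↦ Aₓ maps ℝ onto 𝒫(ρ). Then each measure Z on ρ is the image of Martin's measure under

f_Z(d) = min ⋂{Aₓ ∈ Z : x ≤_T d}.

Comparing the functions f_Z on a cone wellorders β(ρ).

Until Section 7, λ is a Suslin cardinal of cofinality ω and κ = λ⁺. Let Σ be the class of λ-Suslin sets, Π its dual, and Δ = Σ ∩ Π. A set is *small* if it injects into λ.

**(F3)** The following hold.

- κ is a regular Suslin cardinal, and the class of κ-Suslin sets is not selfdual. There is a next Suslin cardinal above κ, and it has cofinality ω.
- Σ has a universal set and is closed under ∃^ℝ and under countable unions and intersections.
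- Δ is closed under unions and intersections of length at most λ (Martin).
- Wellfounded Σ relations have rank < κ (Kunen–Martin).
- Π has the scale property. On a set in Δ, a regular Π-norm has length < κ and its levels are in Δ.

Fix a Π-complete set P with a regular Π-scale ⟨φₙ⟩ into κ, where φ₀ is onto κ. Each φₙ is bounded on Σ subsets of P. Let T^P be the tree of this scale, so that (v,a) ∈ [T^P] implies v ∈ P and φ₀(v) ≤ a(0). Fix also a tree S on ω × λ with p[S] = ℝ ∖ P.

**(F4) (Coding lemma.)** Let ⟨X_ξ : ξ < λ⟩ be nonempty sets of reals. There is a Σ subset of ⋃_ξ X_ξ that meets every X_ξ.

**(F5) (Martin–Woodin [MW].)** If there is a Suslin cardinal above γ, then every tree T on ω × γ is weakly homogeneous. That is, there is a countable set σ of measures such that, for each x ∈ p[T], some countably complete tower from σ concentrates on Tₓ.

Call a closed set E ⊆ κ *good* if there is a function assigning a cofinal ω-sequence to each isolated point of E. Let f_E be the increasing enumeration of E. Let Part(θ) be the statement that for every 2-colouring of the good sets of order type θ, there is a club all of whose good subsets of type θ have the same colour.

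A good set is determined by its isolated points, so this is the usual club form of the partition property for functions of the correct type. Part(κ) implies κ → (κ)^κ.

**(F6) (Martin.)** Let θ ≤ κ, and let x ↦ fₓ assign to each real a partial function from ω·θ to κ. Then Part(θ) holds provided that:

- every total function is some fₓ;
- each set {x : fₓ(ξ) = γ} is in Δ;
- whenever A ∈ Σ and fₓ(ξ) is defined for all x ∈ A, we have sup_{x∈A} fₓ(ξ) < κ.

**(F7)** ([J3, §3], [W].) Let λ be as in case 2 or 3 of Theorem C. Then λ is a Suslin cardinal of cofinality ω, and there is a pointclass Λ such that:

- Λ is closed under Boolean operations and real quantifiers;
- Λ has a countable ≤_L-cofinal subset;
- λ is the supremum of the lengths of the prewellorders in Λ;
- every set in Λ has a scale each of whose norms is in Λ.

In case 2, Λ consists of the sets that are γ-Suslin for some γ < λ. In case 3, it is Martin's envelope of the γ-Suslin sets.

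## 3. From counting to coding

Let I be wellorderable. A map x ↦ Aₓ ⊆ I is a *Δ-family* if {x : i ∈ Aₓ} ∈ Δ for every i ∈ I. We apply this term also to relations and to graphs of partial functions. We say that I is *Δ-coded* if some Δ-family contains every subset of I. This property depends only on |I|, and it passes to subsets and to countable unions.

**Lemma 1.** Let x ↦ ≺ₓ be a Δ-family of relations on a small set I.

(a) For γ < κ, the conditions "i lies in the wellfounded part of ≺ₓ and has rank γ" and "≺ₓ is wellfounded of rank γ" are Δ in x.

(b) The condition "≺ₓ is illfounded" is Σ.

(c) If A ∈ Σ and ≺ₓ is wellfounded for all x ∈ A, then these ranks are bounded below κ.

*Proof.* Part (a) follows by induction on γ from the closure of Δ under small unions and intersections.

For the rest, assume I ⊆ λ. The relation "φ₀(v) ≺ₓ φ₀(v′)" is a small union of Δ sets, so it is Δ in (x,v,v′). This gives (b). For (c), apply the Kunen–Martin theorem to the disjoint sum of these relations over x ∈ A. ∎

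**Lemma 2.** Let ν be a measure on a small set I, and let ⟨Bᵢ : i ∈ I⟩ be sets in Δ. Then

B = {x : x ∈ Bᵢ for ν-almost all i} ∈ Δ.

*Proof.* We first check that Δ is closed under category quantifiers. Let T be a tree on ω × 2 × λ. By (F1), the section p[T]ₓ is comeager in a neighbourhood [s] exactly when there is a countable set W of pairs (a,t) such that:

- (s,∅) ∈ W;
- each (a,t) ∈ W satisfies |a| ≥ |t| and (x↾|t|, a↾|t|, t) ∈ T;
- if (a,t) ∈ W and a′ ⊇ a, then some (a″,t″) ∈ W has a″ ⊇ a′ and t″ ⊋ t.

Enumerating W together with witnesses shows that this condition is λ-Suslin. A set fails to be comeager in [s] exactly when its complement is comeager in a smaller neighbourhood. So for Δ relations the condition is Δ.

Define rᵢ(x) ∈ 2^ω by setting rᵢ(x)(n) = 1 iff ℓₓ(n⌢x) ∈ Bᵢ. Put

R = {(x,y) ∈ ℝ × 2^ω : y ≠ rᵢ(x) for all i}.

Then R ∈ Δ, and its sections are co-countable. Take a regular Π-scale ⟨χₙ⟩ on R.

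Given x, put s₋₁ = ∅. Recursively let (sₙ,αₙ) be the least pair such that sₙ ⊋ sₙ₋₁ and {y ∈ Rₓ : χₙ(x,y) = αₙ} is comeager in [sₙ]. Such a pair exists by (F1). Put u(x) = ⋃ₙ sₙ.

Choose yₙ ∈ [sₙ] ∩ Rₓ with χₘ(x,yₙ) = αₘ for all m ≤ n. The limit property of the scale gives (x,u(x)) ∈ R. By the first paragraph,

D = {n⌢x : u(x)(n) = 1} ∈ Δ.

Suppose that D = ℓₓ⁻¹[B] for some x. By countable completeness, some Bᵢ agrees with B on {ℓₓ(n⌢x) : n < ω}. Then rᵢ(x) = u(x), which contradicts (x,u(x)) ∈ R. Hence D ≰_L B. So B ≤_L ¬D, and B ∈ Δ. ∎

**Corollary.** Suppose I is infinite, small and Δ-coded, ν ∈ β(I), and |γ| ≤ |I|. Then j_ν(γ) < κ.

*Proof.* The set I × γ is Δ-coded. The codes of functions I → γ form a Δ set, and comparison of these functions modulo ν is Δ by Lemma 2. Apply the Kunen–Martin theorem. ∎

**Lemma 3.** Let |I| < Θ. Suppose some Δ-family contains a base for every measure on I. Then I is Δ-coded.

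*Proof.* Suppose A ⊆ I is not a countable union of members of the family. The sets A ∖ ⋃ₙ Aₙ, where each Aₙ ⊆ A is in the family, generate a proper countably complete filter. A measure extending this filter contains A but contains no subset of A from the family, a contradiction.

So every subset of I is such a countable union, and these unions again form a Δ-family. ∎

**Lemma 4.** If λ is thin, then λ is Δ-coded.

*Proof.* Let 𝒰 be universal for Σ. Let Q be the set of pairs (v,x) such that v ∈ P, φ₀(v) < λ, and no v′ ∈ P ∩ 𝒰ₓ has φ₀(v′) = φ₀(v).

Then Q ∈ Π, and membership in Q depends on v only through i = φ₀(v). Write Qᵢ for the corresponding section. Every subset of λ has the form {i : x ∈ Qᵢ}.

Compose φ₀ with a continuous reduction of Q to P, obtaining χ : Q → κ. For η < κ, let Q^η be the set of (v,x) such that χ(v′,x) < η for some v′ with φ₀(v′) = φ₀(v). This is a Σ subset of Q, so χ is bounded on it.

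Hence for all η in some club, Q^η = {(v,x) ∈ Q : χ(v,x) < η}, and this set is in Δ. For such η, the section Qᵢ^η can be defined by either an existential or a universal quantifier over the codes of i. So Qᵢ^η ∈ Δ.

Put Aₓ^η = {i : x ∈ Qᵢ^η}. Since κ is regular, every subset of λ equals Aₓ^η for some x and some η in this club.

For each pair Z ≠ Z′ in β(λ), take the least η in the club for which some Aₓ^η lies in Z ∖ Z′. By thinness, at most λ ordinals η are chosen. Coding their indices by φ₀ gives a single Δ-family 𝒜 that separates all measures on λ. We may assume that 𝒜 is closed under complements.

Let A ∈ Z ∈ β(λ). Some countable intersection of members of Z ∩ 𝒜 is contained in A. Otherwise (F2) would give a measure that omits A and agrees with Z on 𝒜. Now apply Lemma 3 to the countable intersections of members of 𝒜. ∎

## 4. Trees and clubs

**In Sections 4–6, λ is thin.**

Every small set is now Δ-coded. So for θ < κ there is a Δ-family containing all (ω·θ)-sequences of relations on λ. Let fₓ(ξ) be the rank of the ξ-th relation coded by x, when that relation is wellfounded. By Lemma 1 and (F6),

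**Part(θ) holds for all θ < κ.**

**Lemma 5.** There are small sets M_p, uniformly wellordered, and Δ-families of trees y ↦ T_y^p ⊆ M_p, for p < κ, with the following property. For every h : κ → κ there is a real y such that each T_y^p is wellfounded of rank greater than h(p).

*Proof.* Let b(p) be the least strict bound on all the norms of some v ∈ P with φ₀(v) = p. Let M_p = (ω × b(p) × λ)^{<ω}. Let T_y^p consist of the triples (s,a,t) ∈ M_p with (s,a) ∈ T^P and (ℓ_y(s),t) ∈ S.

The ranks of the trees S_u, for u ∈ P, are unbounded in κ. Otherwise Lemma 1 would give P ∈ Δ.

Consider the game in which I plays v, II plays u, and II wins iff

v ∈ P ⇒ (u ∈ P and rank(S_u) > h(φ₀(v))).

The range of a winning strategy for I would be an analytic subset of P. It would be bounded, and II could defeat that strategy. So II has a winning strategy ℓ_y.

Each T_y^p is then wellfounded. It contains a copy of S_{ℓ_y(v)} for some v with φ₀(v) = p, which gives the bound on its rank. ∎

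Call y *total* if every T_y^p is wellfounded, and in that case let h_y(p) be the rank of T_y^p. For arbitrary y put

C_y = {p < κ : p is a limit ordinal, and T_y^α is wellfounded of rank < p for all α < p}.

This is a Δ-family. If y is total, then C_y is a club. By Lemma 5, every club contains such a C_y.

**Lemma 6.** Suppose that for each ξ < λ, 𝒞_ξ is a nonempty family of clubs that is closed under passing to subclubs. Then ⋂_ξ 𝒞_ξ ≠ ∅. Consequently, every wellorderable family of subsets of λ is small.

*Proof.* By (F4), there is a Σ set A of total reals that contains, for each ξ, some y with C_y ∈ 𝒞_ξ. By Lemma 1(c), the function h(p) = sup_{y∈A} h_y(p) takes values below κ. The limit ordinals closed under h form a club that lies in every 𝒞_ξ.

For the second assertion, suppose ⟨A_α : α < κ⟩ are subsets of λ. By Part(1) and the first assertion, there is a club on whose points of cofinality ω each statement "ξ ∈ A_α" has constant truth value. So the A_α are not all distinct. ∎

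Put J(p) = max(λ, sup_{ν∈β(λ)} j_ν(p+1)).

**Lemma 7.** For every h : κ → κ ∖ {0}, there are a club C and a sequence of surjections J(p) → h(p), for p ∈ C.

*Proof.* Let w ↦ ⟨≺_{w,ξ} : ξ < λ⟩ be a Δ-family containing all λ-sequences of relations on λ. Let Q be the set of pairs (w,v) such that v ∈ P, φ₀(v) ≤ λ, and ≺_{w,ξ} is wellfounded for all ξ < φ₀(v). Let |w,v| be the supremum of the ranks of these relations.

By Lemma 1(c), |w,v| is bounded on analytic subsets of Q. As in Lemma 5, we obtain a Lipschitz map τ such that for all (w,v) ∈ Q, the tree S_{τ(w,v)} is wellfounded of rank greater than h(|w,v|).

*The club.* The set of (w,v′) such that φ₀(v′) < λ and ≺_{w,φ₀(v′)} is illfounded is in Σ. Combine a tree for this set with a bounded part of T^P, and treat v′ as part of the witness. This gives a sequence of trees T^ξ on ω × λ, for ξ < λ, where ξ is the first ordinal of the T^P-branch. They satisfy

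{w : ≺_{w,ξ} is illfounded} ⊆ p[T^ξ] ⊆ {w : ≺_{w,ξ′} is illfounded for some ξ′ ≤ ξ}.

By Lemma 1, there is H : κ → κ such that T^ξ_w has rank < H(γ) whenever all ≺_{w,ξ′} with ξ′ ≤ ξ are wellfounded of rank ≤ γ. Let C be the club of limit ordinals above λ that are closed under H.

*The game.* Fix p ∈ C and let c = cf(p). Let T be the join, at a common root, of the trees T^ξ for ξ < c.

In round n, Challenger plays a measure νₙ on some λ^m with 1 ≤ m ≤ n+1. Responder then plays integers w(n) and v(n), and ordinals a(n) < b(c), t(n) < λ and ηₙ < J(p). Here b is the function from Lemma 5. Responder must maintain the following conditions.

1. (v,a) stays in T^P, and a(0) = c.
2. (τ(w,v),t) stays in S.
3. If νᵢ and νⱼ both concentrate on T_w, and νⱼ properly projects to νᵢ, then ηⱼ < k(ηᵢ). Here k is the induced map between the two ultrapowers of the ordinals.

Responder wins iff the play is infinite.

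Challenger wins by listing a countable set of measures that witnesses (F5) for T. Indeed, consider an infinite play against this list. Rule 3 makes every tower from the list that concentrates on T_w illfounded, so w ∉ p[T]. By rule 1, (w,v) ∈ Q. Then rule 2 contradicts the choice of τ.

Assign the usual ranks to the positions won by Challenger, taking a minimum over Challenger's moves and a strict supremum over Responder's legal replies. The ranks that occur form an ordinal.

*The lower bound.* Choose w so that the ranks of the relations ≺_{w,ξ}, for ξ < c, increase cofinally to p. Choose v with φ₀(v) = c and all its norms below b(c). Every nonroot node of T_w has rank < p.

Responder can play this w, this v, and the norms of v. When νₙ concentrates on T_w, she plays as ηₙ the class modulo νₙ of the rank function of T_w. Otherwise she plays 0. These moves satisfy rules 1 and 3, and she remains free to follow any path in S_{τ(w,v)}. So the initial position has rank at least rank(S_{τ(w,v)}), which exceeds h(p).

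Thus the rank function maps a set of positions onto an ordinal greater than h(p). Fix injections into λ of the set of Challenger's moves and of sup_{c≤λ} b(c). Positions are then coded by ordinals below J(p), uniformly in p. The game itself was defined uniformly in p, so we obtain the required sequence of surjections. ∎

Fix a club C* ⊆ (λ,κ) and surjections π_p : J(p) → M_p, for p ∈ C* ∪ {0}.

## 5. Generic points and Theorem A

For wellorderable X, put

N(X) = (λ ⊔ X ⊔ ⨆_{ν∈β(λ)} j_ν(X))^{<ω}.

This is a functor: a map acts on entries by composition, and it fixes the summand λ. A wellorder of X induces one of N(X).

Below, F denotes a finite composite of N and of ultrapower functors j_U. When X ⊆ X′, we regard F(X) as a subset of F(X′). In this way F also acts on partial maps. Countable completeness gives:

(∗) F preserves countable intersections and countable increasing unions.

By thinness and the Corollary, N(X) is small whenever X is small. Since κ is regular, N^k(κ) = ⋃_{γ<κ} N^k(γ).

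Define val : N(κ) → κ as follows. Put val(⟨α⟩) = α for α in the second summand, and let val(⟨[g]_ν⟩) be the ordinal [g]_ν. On one-term sequences from the first summand, let val be a fixed map onto λ+1. Elsewhere let val be 0. Note that J(p) ⊆ val[N(p+1)].

A measure on F(κ) is *generic* if it contains F(C) for every club C.

### Decomposing an ordinal

A *scheme* is a finite sequence ⟨(Cᵢ,yᵢ) : i < m⟩ in which each Cᵢ ⊆ C* is a club, each yᵢ is total, and h_{yᵢ}(p) ≥ min(Cᵢ ∖ (p+1)) for all p. A scheme determines a map d : κ → N(κ).

- d(0) is the empty sequence.
- If α > 0 lies in every Cᵢ, then d(α) = ⟨α⟩.
- Otherwise, let i be least with α ∉ Cᵢ, and let p = max((Cᵢ ∪ {0}) ∩ α). Let n ∈ N(p+1) be least such that π_p(val(n)) has rank α in T_{yᵢ}^p. Put d(α) = ⟨i,p⟩⌢n, with i in the first summand and p in the second.

In the first and third cases, d(α) ∈ N(α).

The map d has a partial left inverse e that depends only on the reals yᵢ. Put e(∅) = 0 and e(⟨α⟩) = α. Put e(⟨i,p⟩⌢n) = α when p < α, n ∈ N(p+1), and π_p(val(n)) has rank α in the wellfounded part of T_{yᵢ}^p. This definition makes sense for arbitrary reals yᵢ.

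Let d⁰ and e⁰ be the identity, and put

d^{k+1} = N(d^k) ∘ d, e^{k+1} = e ∘ N(e^k).

Then e^k ∘ d^k is the identity, and e^k(q) = α implies q ∈ N^k(α+1).

By Lemma 2, applying N to a Δ-family of sets or of partial maps gives a Δ-family. It follows by induction that y ↦ N^k(C_y) and ⟨yᵢ⟩ ↦ e^k are Δ-families. For the latter, note that the intermediate value in the computation of e^{k+1}(q) = α ranges over the small set N(α+1).

**Lemma 8.** For every measure Z on F(κ), there are a scheme and a number k such that the image of Z under F(d^k) is generic on FN^k(κ).

*Proof.* Suppose not. Using DC, build an infinite sequence ⟨(Cₘ,yₘ) : m < ω⟩ whose initial segments are schemes. Writing dₘ for the map given by the first m terms, choose Cₘ so that for every k,

F(dₘ^k)(a) ∉ FN^k(Cₘ) for Z-almost all a.

Let C = ⋂ₘ Cₘ, and put

Xₙ = {α : dₘ^k(α) ∈ N^k(C) for all k,m ≥ n}.

We show by induction that every α < κ lies in some Xₙ. This is clear for α ∈ C. If α ∉ C, then dₘ(α) is eventually equal to a fixed r ∈ N(α). By the induction hypothesis and (∗), r ∈ N(Xₙ) for some n. Hence dₘ^{k+1}(α) = N(dₘ^k)(r) lies in N^{k+1}(C) for all large k and m.

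Choose a in all of the countably many Z-large sets above. By (∗), a ∈ F(Xₙ) for some n. Then F(dₙ^n)(a) ∈ FN^n(C) ⊆ FN^n(Cₙ), a contradiction. ∎

### Counting generic measures

A *type* for F is a pair t = (θ,a) such that Part(θ) holds and a ∈ F(θ). Put

S_t(C) = {F(f_E)(a) : E ⊆ C is good of order type θ}.

Call F *tame* if there is a small set 𝒯 of types such that every club C has a subclub C⁻ with F(C⁻) ⊆ ⋃_{t∈𝒯} S_t(C).

**Lemma 9.** If F is tame, there is a map s : F(κ) → 𝒯 with the following property. For every A ⊆ F(κ), there are a club C and a set B ⊆ 𝒯 such that

A ∩ F(C) = s⁻¹[B] ∩ F(C).

Hence there are at most λ generic measures on F(κ).

*Proof.* By Lemma 6, fix a club C₀ such that for all t,t′ ∈ 𝒯, if S_t(C) ∩ S_{t′}(C) is empty for some club C, then it is empty for C₀. Let s(q) be the least t with q ∈ S_t(C₀). If there is no such t, let s(q) be the least member of 𝒯.

Given A, use Part and Lemma 6 to find a club C ⊆ C₀ such that each S_t(C) is contained in A or disjoint from A. Let B = {t : S_t(C) ⊆ A}.

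Let q ∈ F(C⁻), and choose t′ with q ∈ S_{t′}(C). Then q ∈ S_{s(q)}(C₀) ∩ S_{t′}(C₀). By the choice of C₀, the set S_{s(q)}(C) meets S_{t′}(C). So q ∈ A iff s(q) ∈ B, and the club C⁻ is as required.

It follows that a generic measure is determined by its image under s. Thinness gives the count. ∎

Write C′ for the set of limit points of a club C. Each isolated point of C′ has a canonical cofinal ω-sequence, taken from C.

**Lemma 10.** Every N^k is tame.

*Proof.* Let 𝒯 = {(θ,a) : θ < λ, a ∈ N^k(θ)}, and let C⁻ = C′. Any q ∈ N^k(C′) lies in N^k(X) for some closed bounded initial segment X of C′. Write X as an increasing union of sets Xₙ, each of size < λ.

Let W be the set of isolated points of X, and put

W⁺ = {γ ∈ X : for no n is W ∩ Xₙ ∩ γ cofinal in γ}.

Then W ⊆ W⁺. For γ ∈ W⁺ ∖ W, the ordinals sup(W ∩ Xₙ ∩ γ) lie below γ and are cofinal in γ. So the points of W⁺ have uniformly chosen cofinal ω-sequences.

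Therefore the closure Eₙ of W⁺ ∩ Xₙ is good, and it has order type < λ. The sets Eₙ increase to X. By (∗), q ∈ N^k(Eₙ) for some n, which is what we need. ∎

The product N^k(X) × N^l(X) embeds naturally in N^{m+1}(X), where m = max(k,l). So there are also at most λ measures on N^k(κ) × N^l(κ) that contain N^k(C) × N^l(C) for every club C. We call these measures generic too.

### Proof of Theorem A

We first show that κ is Δ-coded. Let s_k be the map of Lemma 9 for N^k, and let z ↦ B_z be a Δ-family containing all subsets of its range. Consider the sets

(†) e^k[{q ∈ N^k(C_y) : s_k(q) ∈ B_z}],

with parameters k, y, z and the reals that define e. These form a Δ-family, because membership of α is a union of Δ conditions over the small set N^k(α+1).

Let A ∈ Z ∈ β(κ), and choose d^k by Lemma 8. Apply Lemma 9 to the set d^k[A]. This gives a total y and a real z such that

d^k[A] ∩ N^k(C_y) = {q ∈ N^k(C_y) : s_k(q) ∈ B_z}.

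The corresponding set (†) equals {α ∈ A : d^k(α) ∈ N^k(C_y)}, which is a subset of A belonging to Z. By Lemma 3, κ is Δ-coded.

Hence some Δ-family z ↦ ⟨A_z^p : p < κ⟩ contains every sequence of sets A^p ⊆ M_p. Define f_{y,z}(p) = γ iff A_z^p consists of a single node, and this node has rank γ in the wellfounded part of T_y^p.

By Lemma 5, every function κ → κ has this form. The second hypothesis of (F6) follows from Lemma 1(a). The third follows from Lemma 1(c), applied to the subtree below the selected node. So Part(κ) holds. ∎

## 6. The next Suslin cardinal

The main step is to show that j_U N^k is tame when U is generic.

**Lemma 11.** Let U be generic on N^l(κ), and let G be a function on N^k(κ). There are at most λ classes [g]_U such that, for every club C, g(u) ∈ G[N^k(C)] for U-almost all u.

*Proof.* Given such a g, consider the sets

{(u,q) ∈ X × N^k(C) : G(q) = g(u)},

for X ∈ U and C a club. They generate a proper countably complete filter. Any measure extending this filter is generic, and it determines [g]_U. ∎

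A *ladder system* is a sequence ⟨K_α : α < κ⟩ in which each K_α is a cofinal subset of α. Let val⁰ be the identity, let val^{k+1} = val ∘ N(val^k), and put

V(C) = ⋃_k val^k[N^k(C)].

This union is increasing and contains C ∪ (λ+1). By countable completeness, [g]_ν ∈ V(C) whenever ν ∈ β(λ) and g : λ → V(C).

**Lemma 12.** For each club C there is a ladder system all of whose order types lie in V(C).

*Proof.* We may assume C ⊆ C*. Fix y such that ⟨(C,y)⟩ is a scheme. We define K_α by recursion on α. If α ∈ C or α ≤ λ, put K_α = α.

Otherwise let p = max((C ∪ {0}) ∩ α). The map π_p and the rank function of T_y^p give a surjection from J(p) onto α. Its successive record values give an increasing cofinal map from some c ≤ J(p) into α. So it suffices to specify a cofinal subset of c whose order type is in V(C).

- If c ≤ λ, take c itself.
- Otherwise, suppose c < j_ν(p+1) for some ν. Take the least such ν, and write c = [g]_ν with g ≤ p < α. Take the ultraproduct of the sets K_{g(u)}. It does not depend on the choice of g, and its order type is [u ↦ ot K_{g(u)}]_ν, which is in V(C).
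- In the remaining case, {j_ν(p) : ν ∈ β(λ)} is cofinal in c. Take its record values in a fixed enumeration of β(λ) of length at most λ. ∎

**Lemma 13.** Let 𝓕 be the intersection of finitely many generic measures Uᵢ on I = N^l(κ). There is a small set ℋ of classes modulo 𝓕 of functions I → κ with the following property. For every club C and every g : I → C″, there are [t] ∈ ℋ and a good club E ⊆ C such that g = f_E ∘ t modulo 𝓕.

*Proof.* We may assume that the Uᵢ are distinct. Partition I into sets Iᵢ ∈ Uᵢ. We attach three invariants to each g : I → κ. They depend only on the class of g modulo 𝓕, and the set of these classes is wellorderable.

*Order.* Let 𝒴 be the set of measures on I × I that contain X × X for all X ∈ 𝓕. They are generic, so 𝒴 is small. Put

O(g) = {Y ∈ 𝒴 : g(u) < g(u′) for Y-almost all (u,u′)}.

By Lemma 6, O takes at most λ values. If O(g) = O(g₀), then g and g₀ induce the same prewellorder on some X ∈ 𝓕. Otherwise (F2) would give a member of 𝒴 concentrating on the pairs where the two prewellorders disagree.

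*Isolation.* Call i *isolated* for g if there is X ∈ 𝓕 such that, for Uᵢ-almost all u, g(u) is not a limit point of g[X]. The second invariant is the set of isolated i. It takes finitely many values.

*Cofinality.* Let cᵢ(g) be the least value of [u ↦ ot K_{g(u)}]_{Uᵢ} over all ladder systems K. A single system attains all these minima, since at each ordinal we can take the shortest of finitely many ladders. Call such a system *optimal* for g.

Compose an optimal system with the system given by Lemma 12. This does not increase any order type, so cᵢ(g) ∈ j_{Uᵢ}(V(C)) for every club C. By countable completeness, a single k satisfies cᵢ(g) ∈ j_{Uᵢ}(val^k[N^k(C)]) for all clubs C. By Lemma 11, cᵢ takes at most λ values.

It now suffices to find, for each value of the three invariants, one class [t] that works for all g with that value. We then put the least such class into ℋ.

*Choosing t.* Fix g₀ with the given invariants, and a system K⁰ that is optimal for g₀. Let I* be the union of the sets Iᵢ with i isolated.

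For X ∈ 𝓕, form a wellorder L_X by replacing each γ ∈ g₀[X] with a block. The block has order type ot(K⁰_γ)+1 if γ ∈ g₀[X ∩ I*], and it is a single point otherwise. For u ∈ X, let t_X(u) be the position in L_X of the last point of the block of g₀(u).

Shrinking X does not increase t_X. So there is X₀ ∈ 𝓕 such that [t_X] = [t_{X₀}] for all X ⊆ X₀ in 𝓕. We show that this class works.

*Verification.* Let g : I → C″ have the same invariants as g₀. Write n(δ) for the least point of C′ above δ. Then n(δ) is isolated in C′, and δ < γ ∈ C″ implies n(δ) < γ.

Choose X₁ ∈ 𝓕 such that p(γ) = sup(g[X₁] ∩ γ) is less than γ for all γ ∈ g[X₁ ∩ I*]. Take a system K that is optimal for g. For these γ, replace K_γ by

{n(δ) : δ ∈ K_γ and δ ≥ n(p(γ))}.

This does not increase order types, so K is still optimal.

Choose X ⊆ X₀ ∩ X₁ in 𝓕 such that g and g₀ induce the same prewellorder on X, and ot K_{g(u)} = ot K⁰_{g₀(u)} for all u ∈ X ∩ I*. Put

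B = {n(γ) : γ ∈ g[X]} ∪ ⋃{K_γ : γ ∈ g[X ∩ I*]}.

Then B is isomorphic to L_X block by block. In particular, ot(B ∩ g(u)) = t_X(u) for all u ∈ X.

Moreover, B ∩ g(u) is cofinal in g(u) for 𝓕-almost all u. For u ∈ X ∩ I*, this is because B contains K_{g(u)}. For almost all other u, g(u) is a limit point of g[X].

If B is bounded, add to it a tail of the isolated points of C′. Let E be the closure of B. Then E is a good club contained in C, and g(u) = f_E(t_X(u)) for 𝓕-almost all u. ∎

**Lemma 14.** If U is generic on some N^m(κ), then F = j_U N^k is tame for every k.

*Proof.* Let Q_l be the intersection of the sets FN^l(C) over all clubs C. By Lemma 11, applied with G the identity, Q_l is small.

For q ∈ Q_l, put 𝓕_q = {X ⊆ N^l(κ) : q ∈ F(X)}. By (∗), this is a countably complete filter, possibly improper. The value F(g)(q) depends only on the class of g modulo 𝓕_q.

There is no infinite sequence of disjoint 𝓕_q-positive sets Aₙ. Indeed, the complements of the sets ⋃_{n≥r} Aₙ increase to N^l(κ), so by (∗) one of them is in 𝓕_q. Thus 𝓕_q is an intersection of finitely many measures, and all of them are generic.

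Let ℋ_q be given by Lemma 13, whose conclusion is trivial when 𝓕_q is improper. Put

𝒯 = {(κ, F(t)(q)) : l < ω, q ∈ Q_l, [t] ∈ ℋ_q}.

This is a small set. Its members are types, since Part(κ) holds.

Let a ∈ F(C″). Apply Lemma 8 to the principal measure at a. This gives a scheme and a number l such that q = F(d^l)(a) lies in Q_l.

Then d^l[C″] ∈ 𝓕_q. Choose g : N^l(κ) → C″ that agrees with e^l on this set, so that a = F(g)(q). Lemma 13 gives a good club E ⊆ C and a class [t] ∈ ℋ_q such that a = F(f_E)(F(t)(q)). So C⁻ = C″ witnesses tameness. ∎

### Proof of Theorem B

Let λ′ be the least Suslin cardinal above κ. Let κ′ = (λ′)⁺, and let Δ′ ⊇ Δ be the corresponding pointclass. Lemmas 1–3 and the Corollary did not use thinness, so they apply to λ′.

*Step 1: λ′ ≤ sup{j_U(κ) : U ∈ β(κ)}.*

Take a κ-Suslin set p[T] whose complement is not κ-Suslin. We may assume that the first ordinal of each node of T bounds the others. Then whenever Tₓ is wellfounded, its nonroot nodes have rank < κ.

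By (F5), the Martin–Solovay tree for the complement can therefore be taken on the displayed supremum. So the complement is Suslin on that ordinal, which must be at least λ′.

*Step 2: each j_U(κ) is less than κ′ and is Δ′-coded.*

Since κ is Δ-coded, the Corollary at λ′ gives j_U(κ) < κ′. By Lemma 8, we may replace U with an isomorphic generic measure. By Lemma 14, each j_U N^k is tame. Let s_k be its map from Lemma 9, and consider the sets

j_U(e^k)[{q ∈ j_U N^k(C_y) : s_k(q) ∈ B_z}].

These form a Δ′-family, by Lemma 2 at λ′ and the inequality |j_U N^k(κ)| ≤ λ′. Exactly as for (†), Lemmas 8 and 9 show that this family contains a base for every measure on j_U(κ). Now apply Lemma 3.

*Step 3: counting.*

Since cf(λ′) = ω, Steps 1 and 2 show that λ′ is Δ′-coded. By the Corollary, j_Y(γ) < κ′ for every γ < κ′ and every measure Y on a set of size at most λ′.

By Lemma 8, every measure on j_U(κ) is the image of a generic measure Y on some j_U N^k(κ), under some function G. By Lemmas 9 and 14, there are at most λ choices for Y. The image depends only on Y and on [G]_Y, and

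[G]_Y < j_Y(j_U(κ)) < κ′.

Hence |β(j_U(κ))| ≤ λ′.

By Step 1, |β(ρ)| ≤ λ′ for every ρ < λ′. Every measure on λ′ concentrates on some such ρ, because cf(λ′) = ω. So λ′ is thin. ∎

## 7. Proof of Theorem C

All measures on ω are principal, so ω is thin.

In the other two cases, take Λ from (F7) and fix ρ < λ. Fix a prewellorder in Λ of length ρ, with rank function v ↦ |v|. By the Moschovakis coding lemma, there is a surjection x ↦ Aₓ from ℝ onto 𝒫(ρ) such that the relation |v| ∈ Aₓ is in Λ.

Let Z ∈ β(ρ). We claim that Z* = {x : Aₓ ∈ Z} belongs to Λ.

Run the construction from Lemma 2 with Bᵢ = {x : i ∈ Aₓ}, for i < ρ. The relation R is in Λ, so we can use a scale on R whose norms are in Λ. The n-th bit of u(x) is projectively definable from the first n+1 norms. Hence each set Dₙ = {z ∈ D : z(0) = n} is in Λ.

If Z* ∉ Λ, then Dₙ ≤_L Z* for every n, by (F1). Combining these reductions gives D ≤_L Z*. The diagonal argument of Lemma 2 excludes this, and the claim follows.

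Let ⟨Gₙ : n < ω⟩ be ≤_L-cofinal in Λ, and put

βₙ = {Z ∈ β(ρ) : Z* ≤_L Gₙ}.

Code each Z ∈ βₙ by the reals z such that Z* = ℓ_z⁻¹[Gₙ]. Both the set of codes and Kunen's wellorder from (F2) are projectively definable from sets in Λ. So this wellorder induces a prewellorder in Λ, and therefore |βₙ| ≤ λ.

Thus |β(ρ)| ≤ λ for every ρ < λ. Since cf(λ) = ω, it follows that λ is thin. ∎

The Main Theorem follows from Theorems C, B and A by induction on n.
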